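\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\LP}{\mathsf{LP}}
\newcommand{\MV}{\operatorname{MV}}
\newcommand{\vol}{\operatorname{vol}}

\title{Optimal Online Stochastic Allocation with Random Outcomes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal competitive ratio of online matching with stochastic rewards, online matching with patience, and online assortment optimization when arrivals follow a known stationary law. The benchmark sees all arrivals in advance, but not the outcomes of its own actions. In all three problems, with arbitrary item rewards and inventories, the ratio is $1-e^{1-e}\approx0.8206$ for Poisson arrivals, and tends to this value for $n$ i.i.d.\ arrivals as $n\to\infty$. The previous general guarantee was $1-1/e$. The theorem holds for any convex, downward-closed set of sale probabilities, provided each arrival takes at most one unit.

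The proof bounds the benchmark by a linear or convex program with random capacities. We show that a mixed volume, formed from the options of the arrivals, is a supermartingale under every offline policy, and that its Poisson average is an exponential integral. This extends the Poisson--exponential duality of D\"utting, Feldman, and Molina from matchings to arbitrary convex bodies, and gives a short new proof of it. Our policy repeatedly solves the standard fluid program with sampled capacities. When every item has at least $c$ units, it also approaches the ratio $1-1/\sqrt{12c}$, which exceeds the static fluid guarantee for every $c$.
\end{abstract}

\section{Introduction}

In the online matching problem of Karp, Vazirani, and Vazirani~\cite{KVV}, an assignment always succeeds. In most applications it may fail: advertisements go unclicked, offers are declined, and shoppers choose for themselves. Three standard models capture this. In \emph{matching with stochastic rewards}~\cite{MP}, an arrival is offered one item and accepts it with a known probability. In \emph{matching with patience}~\cite{BGL}, several items may be offered in turn. In \emph{assortment optimization}~\cite{GNR}, the arrival is shown a set of items and selects at most one.

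We study these problems when arrivals are drawn from a known law, either as independent Poisson streams or as $n$ i.i.d.\ samples. An offline algorithm that also knew the outcomes would be too strong for any constant ratio. The usual benchmark is therefore a \emph{clairvoyant policy}, which knows all arrivals and learns outcomes only by acting~\cite{GNR,GU,BMR}.

Randomizing according to a fluid linear program gives the ratio $1-1/e$ for stochastic rewards~\cite{BSSX}, and the same argument applies to the choice-based program for assortments~\cite{LvR}. For patience, a sequence of improvements~\cite{BGL,AGM,BSSX2} eventually reached $1-1/e$ as well~\cite{BGMS,BMR}. No policy can do better against the fluid value. To our knowledge, better ratios against the clairvoyant were known only under restrictions, such as large inventories, or unweighted instances with integral rates and a common success probability~\cite{BSSX}.

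When assignments always succeed, the problem has recently been settled. After a line of work running from~\cite{FMMM} to~\cite{HSY}, D\"utting, Feldman, and Molina~\cite{DFM} attained the ratio $1-e^{1-e}$, which Chierichetti, Giacchini, Panconesi, and Vattani~\cite{CGPV} had shown to be an upper bound. They prove that the expected maximum matching equals the expected value of a scheduling problem with exponential job sizes. Their argument starts from Hall's deficiency formula and uses the supermodularity of deficiencies.

Random outcomes remove both ingredients. The benchmark becomes a stochastic dynamic program, and the feasible sale rates no longer form a polymatroid. Revealing the outcomes in advance does not help. If an arrival accepts each of $m$ items independently with probability $1/m$, then one offer succeeds with probability $1/m$, whereas some acceptable item exists with probability about $1-1/e$.

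We show that the optimal ratio is nevertheless the same. We describe each arrival only by the convex set of sale-probability vectors that the seller can induce; Section~\ref{sec:model} gives the details. Write $\ALG$ for the expected reward of an online policy and $\OPT$ for the supremum over clairvoyant policies, and set
\[
\mathsf{CR}=\inf_{\text{instances}}\ \sup_{\text{online policies}}\ \frac{\ALG}{\OPT},
\]
where instances with $\OPT=0$ are excluded.

\begin{theorem}\label{thm:main}
For online allocation with random outcomes and Poisson arrivals,
\[
\mathsf{CR}=1-e^{1-e}.
\]
This is also the optimal ratio for each of the following: matching with stochastic rewards, matching with patience, and assortment optimization with substitutable choice.
\end{theorem}

The guarantee holds even if the clairvoyant chooses the order of the arrivals and interleaves its offers to them.

\subsection{Our Techniques}

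Let $P$ be the set of sale-rate vectors that the arrival streams can support, and let $r$ be the vector of item rewards. The fluid relaxation maximizes $r\cdot y$ over $y\in P$ subject to the inventories. Following~\cite{DFM}, we replace each unit of inventory by an independent unit-exponential capacity. Our main technical result is that this smaller value still bounds the clairvoyant.

\medskip
\noindent\textbf{Theorem (Poisson--exponential inequality, informal)} [see Theorem~\ref{thm:dual}]
No clairvoyant policy earns more in expectation than the fluid program with exponential capacities.

\paragraph{Mixed volumes.}
We first bound the probability of selling every item. With $n$ arrivals and $m$ unit items, we add $n-m$ slack coordinates and turn the option set of each arrival into a convex body in $\R^n$. The potential is the mixed volume of these $n$ bodies. It is linear and monotone in each body, and inserting a coordinate segment projects that coordinate away. These properties correspond to averaging over an outcome, giving up options, and selling an item. They make the potential a supermartingale under every policy.

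Averaging over a Poisson sample turns mixed volumes into ordinary volumes of Minkowski sums. The slack coordinates then sum to an exponential series, and we obtain
\[
\Pp(\text{every item is sold})\le\int_P e^{-(z_1+\dots+z_m)}\,dz .
\]
This explains where the exponential capacities come from.

\paragraph{From selling out to expected reward.}
We next add a stream of arrivals that buy a requested item $i$ with probability $1/r_i$. The expected time this stream needs to clear the leftovers equals the reward left uncollected. Applying the preceding bound at every clearing time and integrating proves the inequality.

\paragraph{The online policy.}
The scheduling analysis of~\cite{DFM} already allows general convex rate regions; what was missing was a bound on the benchmark. We use a sampled version of their posterior policy. In each round, it solves the fluid program with a random capacity for every item. This capacity is the item's cumulative planned sales plus one exponential variable per remaining unit. For unit inventories we use the potential of~\cite{DFM}, and for larger inventories we introduce a quadratic one.

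\subsection{Additional Results}

\paragraph{Efficiency and larger inventories.}
Put
\[
\gamma_c=\max\Bigl\{1-e^{1-e},\ 1-\frac1{\sqrt{12c}}\Bigr\}.
\]
If every item has at least $c$ units, our policy is $(\gamma_c-\varepsilon)$-competitive. The number of fluid programs it solves is polynomial in the total inventory, the total arrival rate, and $1/\varepsilon$ (Theorem~\ref{thm:online}). Static fluid randomization guarantees $1-e^{-c}c^c/c!\approx1-1/\sqrt{2\pi c}$, which is smaller for every $c$. Our guarantee also holds against the optimal online policy, since that policy is weaker than the clairvoyant.

\paragraph{Guarantees for each item.}
For any clairvoyant policy, a single online policy obtains a $\gamma_c-\varepsilon$ fraction of its expected sales of every item (Corollary~\ref{cor:items}).

\paragraph{Exactly $n$ arrivals.}
The guarantees carry over to $n$ i.i.d.\ arrivals with an additive loss of $O(n^{-1/2})$ (Corollary~\ref{cor:fixed}).

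\paragraph{What remains open.}
Our rewards depend on the item and not on the buyer. With buyer-dependent rewards, the ratio is below $0.703$ even for certain outcomes~\cite{HSY}. We do not claim that $\gamma_c$ is optimal for $c\ge2$. We also make no progress on unknown arrival laws or on random-order arrivals.

\subsection{Further Related Work}

\paragraph{Adversarial arrivals.}
Stochastic rewards have been studied mainly under adversarial arrivals~\cite{MP,HZ,GU,U}. There, too, sharper bounds on the clairvoyant have been a principal tool.

\paragraph{Sampling and re-solving.}
Following the conditional expectation of an offline solution is developed as a general method by Kesselheim, Molinaro, Patton, and Singla~\cite{KMPS}. The randomized linear program of Talluri and van Ryzin~\cite{TvR} samples demand and keeps capacity fixed. Our policy samples capacity and keeps demand at its mean.

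\paragraph{Mixed volumes and matchings.}
The mixed volume of axis-parallel boxes is a permanent, a fact closely tied to Egorychev's proof of van der Waerden's conjecture~\cite{Eg}. Postnikov~\cite{Po} computes volumes of Minkowski sums of coordinate simplices through a marriage condition. These static identities motivate our potential. We are not aware of an earlier use of mixed volumes to bound adaptive allocation policies.

\section{From Random Outcomes to Exponential Capacities}\label{sec:model}

We define the model and its benchmark, check that it contains the three problems above, and introduce the relaxation. For a nonnegative vector $z$, write $|z|=\sum_i z_i$.

\subsection{Allocation with Poisson Arrivals}

There are $m$ items. Item $i$ has $c_i\ge1$ units, and each unit sold earns $r_i>0$. An \emph{option set} is a nonempty, compact, convex, downward-closed subset of $\{a\in\R_+^m:|a|\le1\}$. There are finitely many types. Type $\tau$ has an option set $K_\tau$ and arrives on $[0,1]$ according to an independent Poisson process of rate $\lambda_\tau$. All these data are known. Put $\Lambda=\sum_\tau\lambda_\tau$.

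When type $\tau$ arrives, an online policy chooses $a\in K_\tau$ supported on the items in stock. The arrival buys item $i$ with probability $a_i$, buys nothing with probability $1-|a|$, and leaves. The policy observes the outcome.

\subsection{The Clairvoyant Benchmark}

A clairvoyant policy sees the full list of arrivals at the start. Every arrival that is still present has a current option set, initially that of its type.

In a \emph{move}, the policy selects a present arrival, with current set $K$. It chooses a vector $a\ge0$ supported on items in stock, option sets $K^1,\dots,K^\ell$, and numbers $\pi_0,\dots,\pi_\ell\ge0$ such that
\begin{equation}\label{eq:move}
|a|+\sum_{j=0}^\ell\pi_j=1,
\qquad
a+\sum_{j=1}^\ell\pi_jK^j\subseteq K .
\end{equation}
Sums of sets are Minkowski sums. Fresh randomness then decides the outcome. With probability $a_i$, the arrival buys item $i$ and leaves. With probability $\pi_j$, for $j\ge1$, it stays with option set $K^j$. With probability $\pi_0$, it leaves without buying.

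The policy may randomize and adapt to earlier outcomes. It makes a bounded number of moves on each list. We write $\OPT$ for the supremum of its expected reward. Condition~\eqref{eq:move} says that a partial interaction followed by any continuation is one of the original options. Taking $\ell=0$ gives the online action.

\subsection{Three Problems with Random Outcomes}

In \emph{matching with patience}, a type specifies probabilities $p_i$ and a limit on the number of offers. Distinct items are offered one at a time. Item $i$ is accepted independently with probability $p_i$, and an acceptance completes the sale. \emph{Stochastic rewards} is the case of a single offer.

In \emph{assortment optimization}, a type specifies a family of permitted sets, closed under taking subsets, and the probability $\phi(i,S)$ of buying $i$ when $S$ is shown. Only items in stock may be shown. Choice is \emph{substitutable} if $\phi(i,S)\ge\phi(i,S')$ whenever $i\in S\subseteq S'$.

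In each problem, a \emph{plan} is a sequence of offers or a permitted set. It has a vector $v$ of sale probabilities. We let $K_\tau$ be the downward closure of the convex hull of these vectors. The implementations below are standard; see~\cite{AGM,BSSX2} for simulated offers and~\cite{FNS} for sampling smaller assortments.

\begin{proposition}\label{prop:apps}
In each of the three problems:
\begin{enumerate}
\item every $a\in K_\tau$ supported on items in stock can be implemented exactly;
\item every offline policy that knows the arrivals but not the outcomes is a clairvoyant policy;
\item ordinary online matching is a special case.
\end{enumerate}
\end{proposition}

\begin{proof}
For the first claim, bound $a$ by a convex combination of plan vectors and scale each coordinate down. This writes $a$ as a mixture of vectors that are each dominated by one plan and supported on items in stock. We may thus assume that $a\le v$ for a single plan.

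For a sequence of offers, follow the sequence and make the offer of $i$ with probability $a_i/v_i$, where $0/0=0$. Otherwise, simulate that offer with a private coin, and stop if the simulated offer is accepted. Item $i$ is then sold with probability $a_i$.

For an assortment, use induction on the support $S$ of $a$. If $S$ is empty, show nothing. Otherwise, substitutability gives $a\le\phi(\cdot,S)$. Show $S$ with probability $\theta=\min_{i\in S}a_i/\phi(i,S)$. If $\theta=1$, we are done. If not, the vector $(a-\theta\phi(\cdot,S))/(1-\theta)$ is at most $\phi(\cdot,S)$ and has smaller support. Implement it with the remaining probability.

For the second claim, showing an assortment is a move with $\ell=0$. Offering item $i$ is a move with $a=p_ie_i$ and $\pi_1=1-p_i$, where $K^1$ is the option set after this offer has failed. Prefixing $i$ to a remaining sequence gives a permitted sequence, so~\eqref{eq:move} holds.

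For the third claim, take unit rewards and inventories. A vertex with neighborhood $S$ has $p_i=\ind\{i\in S\}$, or buys the first displayed item of $S$ in a fixed order.
\end{proof}

\subsection{The Relaxation}

Let $P=\sum_\tau\lambda_\tau K_\tau$. This set is compact, convex, and downward closed. For a capacity vector $z\in\R_+^m$, define
\begin{equation}\label{eq:lp}
\LP(z)=\max\{r\cdot y:\ y\in P,\ y\le z\}.
\end{equation}
The usual fluid bound is $\LP(c_1,\dots,c_m)$. For stochastic rewards, \eqref{eq:lp} is a linear program with one variable for each type and item. For assortments, it is the choice-based linear program.

Throughout, $Z$ has independent coordinates, and $Z_i$ is a sum of $c_i$ independent unit exponentials. Our relaxation is $\E[\LP(Z)]$. By concavity, it is at most the fluid bound.

We can \emph{split} an item into $c_i$ items of one unit each, with the same reward. A vector belongs to a split option set if adding its coordinates over the copies gives a vector of the original set.

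\begin{lemma}\label{lem:split}
Splitting does not decrease $\OPT$ and does not increase $\E[\LP(Z)]$. Every online policy for the split instance can be run on the original instance with the same expected reward.
\end{lemma}

\begin{proof}
A clairvoyant policy can sell the copies in a fixed order, and the inclusion in~\eqref{eq:move} passes to the split sets. Adding coordinates over copies maps a feasible solution of the split program to one of the original program, with the capacities added. Finally, an online policy implements the summed vector. When an item is sold, it selects the copy with the appropriate conditional probability.
\end{proof}

\section{A Geometric Poisson--Exponential Inequality}\label{sec:dual}

We now bound the clairvoyant by the relaxation.

\begin{theorem}\label{thm:dual}
For every instance with Poisson arrivals,
\[
\OPT\le\E[\LP(Z)].
\]
\end{theorem}

By Lemma~\ref{lem:split}, it suffices to prove this for unit inventories, which we assume for the rest of the section. We first bound the probability of selling out on a fixed list of arrivals. We then average over the list, and finally pass to expected rewards.

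\subsection{Mixed Volumes}

For nonempty compact convex sets $C_1,\dots,C_n\subseteq\R^n$, let $\MV(C_1,\dots,C_n)$ be $n!$ times their mixed volume. In dimension zero, set $\MV=1$. We use the following classical facts~\cite[Sections~5.1 and~5.3]{Sch}.

\begin{itemize}
\item[(M1)] $\MV$ is symmetric and nonnegative. In each argument, it is monotone under inclusion and linear under nonnegative Minkowski combinations.
\item[(M2)] For finitely many such sets $C_\tau$ and numbers $\lambda_\tau\ge0$,
\[
\vol_n\Bigl(\sum_\tau\lambda_\tau C_\tau\Bigr)
=\frac1{n!}\sum_{\tau_1,\dots,\tau_n}\lambda_{\tau_1}\cdots\lambda_{\tau_n}\MV(C_{\tau_1},\dots,C_{\tau_n}).
\]
\item[(M3)] If $e$ is a unit vector and $\Pi$ is the orthogonal projection onto $e^\perp$, then
\[
\MV([0,e],C_2,\dots,C_n)=\MV(\Pi C_2,\dots,\Pi C_n).
\]
\end{itemize}
The simplex $\Delta_n=\{u\in\R_+^n:|u|\le1\}$ has volume $1/n!$, so (M2) gives $\MV(\Delta_n,\dots,\Delta_n)=1$.

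\subsection{A Supermartingale for Clairvoyant Policies}

Let $U\subseteq[m]$ be the set of unsold items, and regard $\R^U$ as a coordinate subspace of $\R^m$. For an option set $K$ and an integer $k\ge0$, define
\[
L_{U,k}(K)=\{(z,u)\in\R_+^U\times\R_+^k:\ z\in K,\ |z|+|u|\le1\}.
\]
The $k$ slack coordinates account for arrivals that will buy nothing. If $n\ge|U|$ arrivals are present, with option sets $K_1,\dots,K_n$, put
\[
\Phi(U;K_1,\dots,K_n)=\MV\bigl(L_{U,k}(K_1),\dots,L_{U,k}(K_n)\bigr),
\qquad k=n-|U|.
\]
If $n<|U|$, put $\Phi=0$. When $U$ is empty, every body equals $\Delta_n$, and hence $\Phi=1$.

\begin{lemma}\label{lem:move}
Consider a move on an arrival with option set $K$, and let $\mathbf K$ list the option sets of the other present arrivals. Then
\[
\Phi(U;K,\mathbf K)\ \ge\ \sum_{i\in U}a_i\,\Phi(U\setminus\{i\};\mathbf K)
+\sum_{j=1}^\ell\pi_j\,\Phi(U;K^j,\mathbf K)
+\pi_0\,\Phi(U;\mathbf K).
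\]
\end{lemma}

\begin{proof}
Let $n$ be the number of present arrivals. If $n<|U|$, every term is zero. Otherwise, put $k=n-|U|$. Let $f$ be a slack coordinate vector if $k\ge1$, and let $f=0$ if $k=0$. We claim that
\begin{equation}\label{eq:incl}
L_{U,k}(K)\ \supseteq\ \sum_{i\in U}a_i[0,e_i]+\sum_{j=1}^\ell\pi_jL_{U,k}(K^j)+\pi_0[0,f].
\end{equation}
Take a point $(z,u)$ of the right side. It is nonnegative, and $|z|+|u|\le|a|+\sum_{j\ge0}\pi_j=1$. Moreover, $z\le a+\sum_{j\ge1}\pi_jz^j$ for some $z^j\in K^j$. This upper bound lies in $K$ by~\eqref{eq:move}, so $z\in K$ by downward closure. The claim follows.

Substitute~\eqref{eq:incl} into the first argument of the mixed volume and expand by (M1). The bodies $L_{U,k}(K^j)$ give the middle sum in the statement.

For any option set $K'$, downward closure shows that projecting $L_{U,k}(K')$ along $e_i$ gives $L_{U\setminus\{i\},k}(K')$. By (M3), the segment $[0,e_i]$ therefore contributes $\Phi(U\setminus\{i\};\mathbf K)$.

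If $k\ge1$, projecting along $f$ gives $L_{U,k-1}(K')$, so the last segment contributes $\Phi(U;\mathbf K)$. If $k=0$, its contribution is nonnegative, while $\Phi(U;\mathbf K)=0$.
\end{proof}

The right side of the lemma is the expected potential after the move. Thus $\Phi$ is a nonnegative supermartingale, and it equals one once all items are sold. Since the number of moves is bounded, we obtain the following.

\begin{corollary}\label{cor:list}
On a list with types $\tau_1,\dots,\tau_n$, every clairvoyant policy sells all items with probability at most $\Phi([m];K_{\tau_1},\dots,K_{\tau_n})$.
\end{corollary}

\subsection{Averaging over Poisson Arrivals}

\begin{proposition}\label{prop:sellout}
Under Poisson arrivals, every clairvoyant policy satisfies
\[
\Pp(\text{all items are sold})\le\Pp(Z\in P).
\]
\end{proposition}

\begin{proof}
The list equals $(\tau_1,\dots,\tau_n)$ with probability $e^{-\Lambda}\lambda_{\tau_1}\cdots\lambda_{\tau_n}/n!$. Lists with $n<m$ contribute nothing. Corollary~\ref{cor:list} and (M2), applied in dimension $n=m+k$, give
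\[
\Pp(\text{all items are sold})\le e^{-\Lambda}\sum_{k\ge0}\vol_{m+k}\Bigl(\sum_\tau\lambda_\tau L_{[m],k}(K_\tau)\Bigr).
\]
The Minkowski sum satisfies
\begin{equation}\label{eq:sum}
\sum_\tau\lambda_\tau L_{[m],k}(K_\tau)\subseteq\{(z,u)\in P\times\R_+^k:\ |u|\le\Lambda-|z|\}.
\end{equation}
Every $z\in P$ has $|z|\le\Lambda$, and the fiber of the right side over $z$ is a simplex of volume $(\Lambda-|z|)^k/k!$. Hence
\[
\Pp(\text{all items are sold})
\le e^{-\Lambda}\int_P\sum_{k\ge0}\frac{(\Lambda-|z|)^k}{k!}\,dz
=\int_Pe^{-|z|}\,dz=\Pp(Z\in P).\qedhere
\]
\end{proof}

\subsection{From Selling Out to Expected Reward}

For unweighted matching, the tail identity in~\cite[Section~3.4]{DFM} compares the deficiency with an independent Poisson count. The next argument realizes that count as an additional arrival stream. Giving this stream random outcomes lets it account for rewards.

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
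Scale the rewards so that $r_i\ge1$ for all $i$. Then
\[
B=\{a\in\R_+^m:r\cdot a\le1\}
\]
is an option set. Fix a clairvoyant policy with expected reward $R$.

After this policy finishes, start an independent Poisson stream of rate one whose arrivals have option set $B$. Give each of them the vector $e_i/r_i$, where $i$ is the first unsold item. Let $T$ be the time at which this stream has sold all remaining items. Selling item $i$ takes an exponential time with mean $r_i$. Therefore
\begin{equation}\label{eq:T}
\E[T]=|r|-R.
\end{equation}

Fix $t\ge0$. The combined procedure, stopped at clearing time $t$, is a clairvoyant policy for the instance with one additional type of rate $t$ and option set $B$. The rate region of this instance is $P+tB$. Proposition~\ref{prop:sellout} gives
\[
\Pp(T\le t)\le\Pp(Z\in P+tB).
\]
Put $D=r\cdot Z-\LP(Z)\ge0$. If $Z=y+b$ with $y\in P$ and $b\in tB$, then $y\le Z$, and so $D\le r\cdot b\le t$. It follows that $\Pp(T>t)\ge\Pp(D>t)$. Integrating over $t$ and using~\eqref{eq:T}, we get
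\[
|r|-R=\E[T]\ge\E[D]=|r|-\E[\LP(Z)].\qedhere
\]
\end{proof}

\begin{remark}[Ordinary matching]
For unweighted matching, every step above is an equality. If the list has a matching covering all items, then $\Phi\ge1$ by Corollary~\ref{cor:list}, and $\Phi\le1$ by monotonicity. Otherwise, some set $A$ of items has fewer than $|A|$ neighbors. More than $n-|A|$ of the bodies then lie in a subspace of dimension $n-|A|$, which forces $\Phi=0$.

The inclusion~\eqref{eq:sum} is an equality because the slack can be divided among the types. The additional arrivals are adjacent to all items, so a maximum matching followed by clearing sells out whenever this is possible. Finally, $D\le t$ implies $Z\in P+tB$. This recovers the duality of~\cite[Theorem~3.1]{DFM}.
\end{remark}

\section{From the Relaxation to an Online Policy}\label{sec:online}

We return to arbitrary inventories and construct a policy that competes with $\E[\LP(Z)]$.

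\begin{theorem}\label{thm:online}
Let $c=\min_i c_i$, $C=\max_i c_i$, and $0<\varepsilon<1/2$. There is an online policy with
\[
\ALG\ge(\gamma_c-\varepsilon)\,\OPT
\]
that solves $\lceil16m(C+\Lambda)^3/\varepsilon\rceil$ programs of the form~\eqref{eq:lp}.
\end{theorem}

\subsection{The Random-Capacity Policy}

For each $z$, fix an optimal solution $Y(z)=\sum_\tau\lambda_\tau a^\tau(z)$ of~\eqref{eq:lp}, with $a^\tau(z)\in K_\tau$. Choosing the lexicographically least optimal tuple $(a^\tau)_\tau$ makes this selection measurable.

The policy records the number $k_i$ of units of item $i$ sold so far, together with a quantity $x_i$. Both start at zero. Divide $[0,1]$ into rounds of equal length $\delta$. In each round, the policy does the following.

\begin{enumerate}
\item Independently for each item, draw $\widetilde Z_i$ as $x_i$ plus the sum of $c_i-k_i$ fresh unit exponentials.
\item Serve every type-$\tau$ arrival in the round with $a^\tau(\widetilde Z)$, after setting the coordinates of items out of stock to zero.
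\item Increase $x_i$ continuously at rate $s_i=Y_i(\widetilde Z)\,\ind\{k_i<c_i\}$.
\end{enumerate}

The second step is feasible by downward closure. Item $i$ sells at rate $s_i$, and two sales never occur simultaneously.

\begin{lemma}\label{lem:law}
In every round, $\widetilde Z$ has the same unconditional law as $Z$.
\end{lemma}

\begin{proof}
Fix $\theta\in\R_+^m$ and consider the bounded process
\[
\Psi=e^{-\theta\cdot x}\prod_i(1+\theta_i)^{-(c_i-k_i)}.
\]
The growth of $x_i$ gives it drift $-\theta_is_i\Psi$. A sale of item $i$ occurs at rate $s_i$ and adds $\theta_i\Psi$. So $\Psi$ is a martingale. At the start of a round, it equals the conditional expectation of $e^{-\theta\cdot\widetilde Z}$. Its initial value is $\E[e^{-\theta\cdot Z}]$, so the two Laplace transforms agree.
\end{proof}

\subsection{A One-Item Comparison}

Fix an item $i$. In this subsection and the next, write $c,x,k,s$ for $c_i,x_i,k_i,s_i$. Put
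\[
\eta=x+c-k,\qquad \bar y=\E[Y_i(Z)],\qquad \mu=\max_{y\in P}y_i\le\Lambda .
\]
Both $x$ and $s$ always lie in $[0,\mu]$.

Call a function $V(t,x,k)$, continuously differentiable in $(t,x)$, a \emph{certificate of value $\gamma$} if there are continuous functions $w(t,x,k)$, $w_0(t)\ge0$, and $\kappa(t)\ge0$ with the following properties.

\begin{itemize}
\item[(C1)] $V(t,x,c)=c$, \ $V(1,x,k)\le k$, \ $V(0,0,0)=c\int_0^1w_0$, \ and \ $\gamma=\int_0^1(w_0-\kappa)$.
\item[(C2)] For $k<c$ and $s\ge0$,
\[
\partial_tV+s\bigl(\partial_xV+V(t,x,k+1)-V(t,x,k)\bigr)\ge-w(t,x,k)(\eta-s)-\kappa(t)s .
\]
\item[(C3)] For $k<c$, we have $w(t,x,k)\le w_0(t)$ and $|w(t,x,k)|\le2+x$, and $w$ is $2$-Lipschitz in $x$.
\end{itemize}

\begin{lemma}\label{lem:compare}
If the item has a certificate of value $\gamma$, then its expected sales are at least
\[
\gamma\bar y-8\delta\mu(c+\mu)^2 .
\]
\end{lemma}

\begin{proof}
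Let $y(t)=Y_i(\widetilde Z)$ be the planned rate in the round containing $t$, and define
\[
H(t,x,k,y)=\ind\{k<c\}\,w(t,x,k)(x+c-k-y).
\]
The left side of (C2) is the drift of $V$ while the item is in stock. Afterwards, $V$ is constant. Lemma~\ref{lem:law} gives $\E[s(t)]\le\E[y(t)]=\bar y$. By Dynkin's formula, (C1), and (C2),
\begin{equation}\label{eq:dynkin}
\E[k(1)]\ge c\int_0^1w_0-\int_0^1\E\bigl[H(t,x(t),k(t),y(t))\bigr]\,dt-\bar y\int_0^1\kappa .
\end{equation}

Fix $t$, and let $t'$ be the start of its round. Let $\mathcal F$ be the history at $t'$, just before sampling. The conditional mean of $\widetilde Z_i$ is $\eta(t')$, and $Y_i(\widetilde Z)\le\widetilde Z_i$. Hence
\[
g:=\E[\eta(t')-y(t)\mid\mathcal F]\ge0,
\]
and Lemma~\ref{lem:law} gives $\E[g]=c-\bar y$. Using (C3) and $w_0\ge0$,
\begin{equation}\label{eq:frozen}
\E\bigl[H(t,x(t'),k(t'),y(t))\bigr]
=\E\bigl[\ind\{k(t')<c\}\,w(t,x(t'),k(t'))\,g\bigr]
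\le w_0(t)(c-\bar y).
\end{equation}

It remains to compare the states at $t'$ and $t$. For $x,y\in[0,\mu]$, condition (C3) shows that $|H|\le2(c+\mu)^2$ and that $H$ is $4(c+\mu)$-Lipschitz in $x$. Between $t'$ and $t$, the item has a sale with probability at most $\mu\delta$, and $x$ grows by at most $\mu\delta$. Replacing $t'$ by $t$ on the left of~\eqref{eq:frozen} therefore changes it by at most
\[
4(c+\mu)^2\mu\delta+4(c+\mu)\mu\delta\le8\delta\mu(c+\mu)^2 .
\]
Substituting into~\eqref{eq:dynkin} cancels the terms $c\int w_0$ and proves the lemma.
\end{proof}

\subsection{Two Certificates}

The first certificate is the comparison value from~\cite[Section~4.2]{DFM}.

\begin{lemma}\label{lem:unit}
An item with $c=1$ has a certificate of value $1-e^{1-e}$.
\end{lemma}

\begin{proof}
Write $v=e^{1-t}$ and set
\[
V(t,x,0)=1-e^{-(1+x)(v-1)},\qquad V(t,x,1)=1,\qquad w(t,x,0)=v\,e^{-(1+x)(v-1)} .
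\]
Take $w_0(t)=w(t,0,0)$ and $\kappa=0$. At $k=0$, differentiation gives
\[
\partial_tV=-(1+x)w,\qquad \partial_xV+1-V=w .
\]
So (C2) holds with equality. Also $V(1,x,0)=0$, and the first identity gives $\int_0^1w_0=V(0,0,0)=1-e^{1-e}$. This is (C1). Finally, $0\le w\le w_0=ve^{1-v}\le1$ and $|\partial_xw|=(v-1)w\le2$, which is (C3).
\end{proof}

For larger inventories, we track the amount by which total sales would exceed the stock if the item sold at rate $\eta$ until the deadline:
\[
\Omega=k+(1-t)\eta-c=(1-t)x-t(c-k).
\]
A sale at time $t$ changes $\Omega$ by only $t$. Early randomness is thus largely corrected, which is the source of the gain over static policies.

\begin{lemma}\label{lem:large}
An item with $c\ge3$ has a certificate of value $1-1/\sqrt{12c}$.
\end{lemma}

\begin{proof}
Let $b=\sqrt{c/3}\in[1,c]$ and $\varphi(\omega)=((\omega+b)^+)^2/(4b)$. The function $\varphi$ is nonnegative, nondecreasing, and convex. It satisfies $\varphi(\omega)\ge\omega$, and $\varphi'$ is $1/(2b)$-Lipschitz. Put $V=c$ when $k=c$. For $k<c$, set
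\[
V=c+\Omega-\varphi(\Omega),\qquad w=1-\varphi'(\Omega),\qquad w_0(t)=1-\varphi'(-ct),\qquad \kappa(t)=\frac{t^2}{4b}.
\]
Note that $w_0\ge1/2$.

At $t=1$, we have $c+\Omega=k$, so $V\le k$. Since $\varphi(-c)=0$,
\[
c\int_0^1w_0=c-\varphi(0)=V(0,0,0).
\]
The value of the certificate is $1-b/(4c)-1/(12b)=1-1/\sqrt{12c}$. This proves (C1).

For (C2), we have $\partial_tV=-w\eta$ and $\partial_xV=(1-t)w$. A sale increases $\Omega$ by $t$, so
\[
V(t,x,k+1)-V(t,x,k)\ge t-\varphi(\Omega+t)+\varphi(\Omega)\ge tw-\frac{t^2}{4b}.
\]
The first inequality also holds when $k+1=c$, because $c\ge c+\omega-\varphi(\omega)$ for all $\omega$. Adding these terms gives (C2).

Finally, $-ct\le\Omega\le x$. Convexity gives $w\le w_0$. Since $b\ge1$, we have $0\le\varphi'(\Omega)\le(x+1)/2$, and $w$ is $\tfrac12$-Lipschitz in $x$. This proves (C3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:online}]
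Split every item that has exactly two units. There are now at most $2m$ items. By Lemma~\ref{lem:split}, it suffices to prove the guarantee for the split instance.

By Lemmas~\ref{lem:unit} and~\ref{lem:large}, every item has a certificate of value at least $\gamma_c$, where $c$ is the original minimum inventory. Here we use $1-1/\sqrt{24}<1-e^{1-e}<1-1/\sqrt{36}$.

Write $\mu_i=\max_{y\in P}y_i$. Using only item $i$ in~\eqref{eq:lp} shows that
\[
\E[\LP(Z)]\ge r_i\,\E[\min\{\mu_i,Z_i\}]\ge r_i(1-e^{-\mu_i})\ge\frac{r_i\mu_i}{1+\mu_i}.
\]
Multiply the bound of Lemma~\ref{lem:compare} by $r_i$ and sum over items. Since $\sum_ir_i\E[Y_i(Z)]=\E[\LP(Z)]$, we obtain
\[
\ALG\ge\bigl(\gamma_c-16\,\delta\,m(C+\Lambda)^3\bigr)\,\E[\LP(Z)].
\]
With the stated number of rounds, the factor is at least $\gamma_c-\varepsilon$. Theorem~\ref{thm:dual} completes the proof.
\end{proof}

Because the rewards are arbitrary, the guarantee can be met for all items at once.

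\begin{corollary}\label{cor:items}
Suppose a clairvoyant policy sells $\rho_i$ units of item $i$ in expectation. For every $\varepsilon>0$, some online policy sells at least $(\gamma_c-\varepsilon)\rho_i$ units of every item $i$ in expectation.
\end{corollary}

\begin{proof}
Let $X\subseteq\R_+^m$ be the closure of the set of vectors dominated by the expected sales of an online policy. It is compact and downward closed. It is convex because policies may randomize. If $\gamma_c\rho\notin X$, some $r\ge0$ satisfies $\max_{x\in X}r\cdot x<\gamma_c\,r\cdot\rho$. A small perturbation makes $r$ strictly positive, contradicting Theorem~\ref{thm:online}. So $\gamma_c\rho\in X$, and a sufficiently close approximation gives the claim.
\end{proof}

\section{Transfer to Exactly $n$ Arrivals and Tightness}\label{sec:fixed}

Fix a law on the types. Let $\OPT_k$ be the clairvoyant value for $k$ independent arrivals from this law. The Poisson instance of total rate $n$ has value $\OPT=\E[\OPT_N]$, where $N$ is Poisson with mean $n$. Put
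\[
\beta_n=\frac{\E[(N-n)^+]}n=\frac{\E[(n-N)^+]}n=e^{-n}\frac{n^n}{n!}\le\frac1{\sqrt{2\pi n}} .
\]
The next lemma adapts the simulation in~\cite[Section~5]{DFM}, which refines an earlier one of Yan, to random outcomes.

\begin{lemma}\label{lem:transfer}
We have $\OPT\ge(1-\beta_n)\OPT_n$. Every online Poisson policy yields an online policy for $n$ arrivals whose expected reward satisfies $\ALG_n\ge\ALG-\beta_n\OPT_n$.
\end{lemma}

\begin{proof}
Let $k\le l$, and take an online or clairvoyant policy for $l$ arrivals with expected reward $R$. Place $k$ real arrivals, in order, at a uniformly random set of $k$ positions. Fill the other positions with fictitious independent types, and simulate their outcomes. Units sold to fictitious arrivals are withheld.

This is a policy of the same kind for $k$ arrivals. The simulated execution has its original law and is independent of which positions are real. Its real reward is therefore $(k/l)R$ in expectation. In particular, $\OPT_k\ge(k/l)\OPT_l$. Also $\OPT_l\ge\OPT_k$, since extra arrivals can be ignored. Hence
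\[
\OPT\ge\E[\min\{1,N/n\}]\,\OPT_n=(1-\beta_n)\OPT_n .
\]

For the second claim, sample $N$ and the Poisson arrival times in advance. If $N\le n$, run the Poisson policy on the first $N$ real arrivals. If $N>n$, add fictitious arrivals as above. Given $N$, the simulated reward has mean at most $\OPT_N$. The expected loss is thus at most
\[
\E\bigl[\ind\{N>n\}(1-n/N)\,\OPT_N\bigr]\le\E\Bigl[\frac{(N-n)^+}n\Bigr]\OPT_n=\beta_n\OPT_n .\qedhere
\]
\end{proof}

For the upper bounds we use the construction of~\cite{CGPV}. It gives unweighted matching instances with $n$ i.i.d.\ arrivals from a known law on which every online policy has ratio at most $1-e^{1-e}+o(1)$ as $n\to\infty$. On these instances, the clairvoyant value is the expected size of a maximum matching.

\begin{corollary}\label{cor:fixed}
For $n$ i.i.d.\ arrivals and minimum inventory $c$, the optimal competitive ratio is at least
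\[
\gamma_c-\frac2{\sqrt{2\pi n}} .
\]
Over all inventories, the optimal ratio tends to $1-e^{1-e}$ as $n\to\infty$, in the general model and in each of the three problems.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:online} and Lemma~\ref{lem:transfer} give $\ALG_n\ge(\gamma_c-\varepsilon-2\beta_n)\OPT_n$ for arbitrarily small $\varepsilon$. The upper bound is that of~\cite{CGPV}. Proposition~\ref{prop:apps} transfers both bounds to the three problems.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Letting $\varepsilon\to0$ in Theorem~\ref{thm:online} gives $\mathsf{CR}\ge1-e^{1-e}$. For the converse, consider the Poisson versions of the instances of~\cite{CGPV}. By Lemma~\ref{lem:transfer}, every online policy on them satisfies
\[
\frac{\ALG}{\OPT}\le\frac{\ALG_n/\OPT_n+\beta_n}{1-\beta_n}\le1-e^{1-e}+o(1).
\]
In each of the three problems, Proposition~\ref{prop:apps} shows that our policy can be implemented, that the offline benchmark is at most $\OPT$, and that the hard instances are available. The ratio is therefore the same in each.
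\end{proof}

\end{document}
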